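\documentclass[a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\iu}{\mathrm i}
\newcommand{\Alg}{\mathfrak A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}

\title[A converse to gap labelling]{A converse to gap labelling:\\ The phases of magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

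\begin{document}

\begin{abstract}
The gap labelling theorem attaches two integers $(c_0,c_1)$ to each spectral gap of a periodic magnetic Schr\"odinger operator in the plane: the integrated density of states in the gap is $c_0+c_1\varphi$, where $\varphi$ is the flux per cell and $c_1$ is the Chern marker.

We prove the converse. Every label of positive density occurs, and any two operators with the same label can be deformed into each other without closing the gap, by changing only the electric and magnetic fields. More generally, the Fermi projection defines a weak homotopy equivalence from the space of gapped scalar Schr\"odinger operators to the space of all projections in the observable algebra. This holds in every dimension $n\ge2$, at rational and irrational flux, with or without periodicity. In the plane the deformations modulate the magnetic field. In dimension $n\geq 3$, and in films of any thickness, the field may be any fixed nonzero constant and only the electric potential needs to vary.

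The proof shows that nonlocal terms in a gapped Hamiltonian can be traded for local ones. In the plane this is done by forcing the wave function to be holomorphic on a thin grid, and in higher dimensions by thin wires carrying Aharonov--Bohm phases.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Consider electrons in the plane, subject to a $\Z^2$-periodic potential and to a magnetic field with $\varphi=b/2\pi$ flux quanta per cell. If the Fermi energy lies in a spectral gap, the number of electrons per cell is
\begin{equation}\label{wannier}
\mathcal I=c_0+c_1\varphi,\qquad c_0,c_1\in\Z .
\end{equation}
Wannier \cite{W} found this rule in 1978 for the Hofstadter model. In 1982, St\v reda \cite{St} and Thouless {\sl et al.}\ \cite{TKNN} identified $c_1$ with the Hall conductance and with a Chern number. Bellissard \cite{Be} derived \eqref{wannier} at all fluxes from the $K$-theory of the observable algebra. Cornean, Monaco and Moscolari \cite{CMM} obtained the linear law for continuum Bloch--Landau Hamiltonians by magnetic perturbation theory, and extended it, to first order, to slowly varying fields.

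The label $(c_0,c_1)$ cannot change as long as the gap stays open. To know that the labels \emph{classify} insulators one needs the converse: every label should occur, and two systems with the same label should be connected by a gapped path. In 1983, Avron, Seiler and Simon \cite{ASS} showed that Chern numbers are the only homotopy invariants of abstract families of matrices with simple spectrum over the two-dimensional Brillouin zone. Rieffel's cancellation theorems \cite{R83,R88} play the same role at irrational flux. Kitaev's table \cite{K} extends the stable classification to other dimensions and symmetries, and Chung and Shapiro \cite{CS} have recently realized this table as the set of path components of a space of disordered lattice Hamiltonians.

In these results the deformations may create arbitrary hopping terms between arbitrary orbitals. A Schr\"odinger operator has no such freedom. Its kinetic energy is fixed, and only the electromagnetic potentials can be changed. Continuum and lattice classifications need not agree, as Shapiro and Weinstein \cite{SW2} showed for the Su--Schrieffer--Heeger chain. For Schr\"odinger operators, labels have been computed in asymptotic regimes, such as weak potentials \cite{TKNN,L} and deep wells \cite{SW1}, and planar photonic crystals with prescribed Chern numbers were recently constructed in \cite{AGQ}. To our knowledge, the path components of the space of gapped magnetic Schr\"odinger operators have not been determined in any dimension $n\geq2$.

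\subsection{Goals and structure}
We determine the whole weak homotopy type of this space. Theorem \ref{main} states that it is that of the space of projections in the observable algebra. Thus Schr\"odinger operators realize all the phases predicted by the algebraic theory and have no further ones. In the periodic case the labels are complete invariants (Corollary \ref{labels}).

Theorem \ref{main} is an $h$-principle in the sense of Gromov \cite{G}. We first solve the deformation problem with nonlocal terms in the Hamiltonian, and then remove them. The removal rests on our second result, Theorem \ref{local}.

We prove Theorem \ref{main} and Corollary \ref{labels} in Section \ref{s2}, and Theorem \ref{local} in Section \ref{s3}. Appendix \ref{appA} contains the elementary facts about the observable algebra. Appendix \ref{appB} recalls the known results on noncommutative tori which are needed for the corollary.

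\subsection{The space of gapped Hamiltonians}
The configuration space $X$ has dimension $n$ and carries an action of $\Z^d$ by translations. It is one of the following: the \emph{plane} $\R^2$, with $n=d=2$; a \emph{film} $\R^2\times(\R/h\Z)$ of thickness $h>0$, with $n=3$ and $d=2$; or $\R^n$, with $n=d\ge3$. We denote by $\Omega$ the unit cell, a box centered at the origin.

Let $A$ be an antisymmetric linear map of $\R^d$, viewed as a vector potential on $X$ with constant field $B$. For $d=2$ we have $A(x)=\frac b2(-x_2,x_1)$. We set
\[
\nabla_A=\nabla-\iu A,\qquad H_0=\nabla_A^*\nabla_A,\qquad (\tau_yu)(x)=e^{\iu A(y)\cdot x}u(x-y).
\]
The magnetic translations $\tau_y$ commute with $\nabla_A$.

To treat periodic and non-periodic systems together, we fix a unital, translation invariant $C^*$-subalgebra $\cC\subset\ell^\infty(\Z^d)$. Let $\cE$ be the space of real smooth functions $V$ on $X$, bounded together with all their derivatives, such that $(V(x+\gamma))_{\gamma\in\Z^d}\in\cC$ for every $x$. Its topology is that of uniform convergence of each derivative. The choice $\cC=\C$ gives the periodic functions, $\cC=\ell^\infty(\Z^d)$ imposes no covariance, and intermediate choices describe quasi-periodic or random crystals. For $a\in\cE^n$ and $V\in\cE$ let
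\[
H(a,V)=(-\iu\nabla-A-a)^2+V\qquad\text{on }L^2(X).
\]
We consider three classes of potentials:
\begin{enumerate}[label=(\alph*)]
\item $X$ is the plane, $B$ is arbitrary, and both $a$ and $V$ vary;
\item $X$ is the plane, $B$ is arbitrary, $a$ varies, and $V$ ranges over the constants;
\item $X$ is a film or $\R^n$ with $n\ge3$, $B\ne0$, $a=0$, and only $V$ varies.
\end{enumerate}
The Fermi energy is absorbed in $V$. A self-adjoint operator $K$ is called \emph{gapped} if $0\notin\sigma(K)$, and its Fermi projection is $\Pi(K)=\mathbf 1_{(-\infty,0)}(K)$. We denote by $\cG$ the set of pairs $(a,V)$ in the given class for which $H(a,V)$ is gapped.

The \emph{observable algebra} $\Alg$ is the norm closed linear span of the operators
\begin{equation}\label{gen}
\sum_{\gamma\in\Z^d}\omega(\gamma)\,|\tau_\gamma f\rangle\langle\tau_\gamma f'|,\qquad \omega\in\cC,\quad f,f'\in C_c^\infty(X).
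\end{equation}
It is the usual twisted crossed product $\cC\rtimes_B\Z^d$, tensored with the compact operators. Let $\cP$ be its space of orthogonal projections, with the norm topology. The Fermi projection is a continuous map $\Pi:\cG\to\cP$, see Appendix \ref{appA}.

\begin{theorem}\label{main}
In each of the cases {\rm(a), (b), (c)}, and for every $\cC$, the map $\Pi:\cG\to\cP$ is a weak homotopy equivalence. In particular:
\begin{enumerate}[label={\rm(\roman*)}]
\item every projection in $\Alg$ is homotopic to the Fermi projection of an element of $\cG$;
\item two elements of $\cG$ are joined by a path in $\cG$ if and only if their Fermi projections are homotopic in $\cP$.
\end{enumerate}
\end{theorem}

Suppose now that $\cC=\C$ and $d\in\{2,3\}$. The flux $\varphi=B/2\pi$ is a number for $d=2$ and a vector for $d=3$. Every gap has a label $(c_0,c_1)$, where $c_0\in\Z$ and $c_1$ is the Chern marker, which lies in $\Z$ or $\Z^3$ respectively. The density is $\mathcal I=c_0+c_1\cdot\varphi$. The label $(0,0)$ belongs to the gap below the spectrum.

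\begin{corollary}\label{labels}
Let $\cC=\C$ and $d\in\{2,3\}$.
\begin{enumerate}[label={\rm(\roman*)}]
\item Fix $B$. In each of the cases {\rm(a), (b), (c)}, a nonzero label occurs if and only if $c_0+c_1\cdot\varphi>0$, and the gapped potentials with a given label form a path connected set.
\item Let $B$ vary as well, over all values, in case {\rm(a)} or {\rm(b)}, or with $a=0$ on $\R^3$. Then the path components of the set of gapped triples $(B,a,V)$ correspond bijectively to the labels with $c_1\ne0$ or $c_0\ge0$.
\end{enumerate}
\end{corollary}

In other words, each line of the Wannier diagram is exactly one phase.

\begin{remark}
We mention three further consequences.

First, take two planar Bloch--Landau Hamiltonians with the same $b\neq0$, smooth periodic potentials and the same label. On a sufficiently thin film they remain gapped and keep their label, because the nonconstant transverse modes have positive energy. They are therefore connected by electric potentials on that film.

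Second, take two periodic band insulators in $\R^3$, without magnetic field and with the same number of filled bands. They are connected by electric potentials once any sufficiently weak nonzero constant field is switched on.

Third, in the periodic case at rational flux, $\cG$ is weakly equivalent to the space of maps from $\mathbb T^d$ to $\coprod_m BU(m)$. Hence every family of Bloch bundles over a finite complex, and in particular every Thouless pump, comes from a family of scalar Schr\"odinger operators, which is unique up to homotopy.
\end{remark}

\begin{remark}
The assumption $B\ne0$ in (c) is necessary, since for $B=0$ and $a=0$ the operator is real and its Chern markers vanish. We do not settle the strictly planar problem with $a=0$ and $b\neq0$. We also give no quantitative bounds: along our paths the potentials may be large and the gap small.
\end{remark}

\subsection{Replacing nonlocal terms by local ones}
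Let $\cH^j$ be the space of functions whose covariant derivatives of order at most $j$ are in $L^2$. Its norm $\|\cdot\|_j$ is equivalent to $\|(H_0+1)^{j/2}\cdot\|$. We write $\|u\|_{1,Q}^2=\int_Q(|\nabla_Au|^2+|u|^2)$, and we fix an integer $k>n/2+1$.

An \emph{elementary form} is a nonlocal form
\[
F(u)=\pm\sum_{\gamma\in\Z^d}\omega(\gamma)\,|\langle\tau_\gamma f,u\rangle|^2,\qquad 0\le\omega\in\cC,\quad f\in C_c^\infty(X).
\]
We identify it with the corresponding operator in $\Alg$. A \emph{local form} is
\[
g(u)=\int_X\big(\sigma|\nabla_Au|^2+2\alpha\cdot \mathbf j(u)+U|u|^2\big),\qquad \mathbf j(u)=\operatorname{Im}(\bar u\,\nabla_Au),
\]
where $\sigma,U\in\cE$, $\alpha\in\cE^n$ and $\sigma\ge0$. For $n\geq3$ we also require $\alpha=0$.

\begin{theorem}\label{local}
Let $X$ be the plane, or let $n\ge3$ and $B\ne0$. Given elementary forms $F_1,\dots,F_L$ and $\delta>0$, there exist local forms $g_1,\dots,g_L$ and a bounded linear map $J:\cH^k\to\cH^1$ such that, for all $i$,
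\begin{align}
g_i(u)&\ge F_i(u)-\delta\|u\|_1^2, && u\in\cH^1,\label{low}\\
g_i(Ju)&\le F_i(u)+\delta\|u\|_k^2, && u\in\cH^k,\label{up}\\
\|Ju-u\|_1&\le\delta\|u\|_k, && u\in\cH^k.\label{close}
\end{align}
\end{theorem}

These are uniform versions of the two inequalities defining Mosco convergence. For $n\ge3$ we adapt an idea from homogenization theory: thin, highly conducting fibres produce nonlocal energies \cite{BB}. Camar-Eddine and Seppecher \cite{CES} used it to show that diffusion functionals are dense among Dirichlet forms. The magnetic field allows us to give each fibre an arbitrary phase, which removes the sign constraint obeyed by Dirichlet forms.

Fibres do not have this effect in the plane \cite{BCD}. There we use weighted $\bar\partial$-energies, as in the Aharonov--Casher theorem \cite{AC}, together with the analytic continuation argument which makes Toeplitz operators dense in the compact operators \cite{BC,E}.

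\section{Proof of Theorem \ref{main} and Corollary \ref{labels}}\label{s2}

\subsection{Proof in cases (a) and (c)}
Let $\DD$ be a closed disc of dimension $m\ge0$. Suppose that we are given a continuous map $\DD\ni p\mapsto P_p\in\cP$, and a continuous family $H_p=H(a_p,V_p)$ in $\cG$, defined for $p\in\partial\DD$, with $\Pi(H_p)=P_p$. By the standard criterion for weak equivalences \cite[Chapter 9]{M}, it suffices to extend this family to a map $\DD\to\cG$ whose Fermi projection is homotopic to $P$ relative to $\partial\DD$.

A \emph{generalized Hamiltonian} is a triple $(a,V,F)$, with $(a,V)$ in the given class and $F=F^*\in\Alg$. We write it as $K=H(a,V)+F$. If $K$ is gapped, then $\Pi(K)$ belongs to $\cP$ and depends continuously on the triple (Lemma \ref{algebra}). We first find an extension by generalized Hamiltonians. We then deform it, relative to $\partial\DD$, until $F=0$.

\subsubsection{Step 1: a nonlocal extension}
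Extend $(a_p,V_p)$ continuously to $\DD$ within the given class, disregarding the gap. For a large constant $M$, put
\[
K_p=H_p+M(1-2P_p).
\]
We claim that $K_p$ is gapped for large $M$, and that $\Pi(K_p)\to P_p$ in norm as $M\to\infty$, uniformly in $p$.

Let $|z+1|=1$ and $G=(M^{-1}H_p+1-z)^{-1}$. Since $H_p\ge-C$, for large $M$ we have $\|G\|\le2$, and $G$ is holomorphic inside this circle. If $T$ has the form \eqref{gen}, then $H_pT$ is bounded uniformly in $p$, so
\[
GT-(1-z)^{-1}T=-(1-z)^{-1}M^{-1}GH_pT\longrightarrow0 .
\]
By density and compactness, $GP_p$ converges in norm to $(1-z)^{-1}P_p$, uniformly in $p$ and $z$. Taking adjoints gives the same limit for $P_pG$. Hence $1-2GP_p$ is invertible for large $M$, and
\[
(M^{-1}K_p-z)^{-1}-G=(1-2GP_p)^{-1}\,2GP_pG\longrightarrow\Big(\frac1{-1-z}-\frac1{1-z}\Big)P_p .
\]
The circle passes through $0$ and encloses the negative spectrum of $M^{-1}K_p$. The Riesz formula proves the claim.

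Fix $M$ such that $\|\Pi(K_p)-P_p\|<1$ for all $p$. For $p\in\partial\DD$, the operators $H_p+s(1-2P_p)$, $0\le s\le M$, are gapped and have Fermi projection $P_p$. Therefore
\[
\mathbf 1_{(1/2,\infty)}\big((1-t)P_p+t\,\Pi(K_p)\big),\qquad 0\le t\le1,
\]
is a homotopy relative to $\partial\DD$. Attach a collar to $\DD$ on which $s$ decreases from $M$ to $0$, and identify the enlarged disc with $\DD$. After renaming, we have a gapped family
\[
K_p=H(a_p,V_p)+F_p,\qquad p\in\DD .
\]
It extends the given family, it has $F_p=0$ on $\partial\DD$, and its Fermi projection is homotopic to $P$ relative to $\partial\DD$.

\subsubsection{Step 2: reduction to elementary forms}
By polarization, and by splitting a real $\omega$ into its positive and negative parts, finite sums of elementary forms are dense in the self-adjoint part of $\Alg$. Cover $\DD$ by finitely many open sets on which $F_p$ varies little. On each set approximate $F_p$ by such a sum, choosing zero if the set meets $\partial\DD$, and glue with a partition of unity. If the approximation is good enough, linear interpolation keeps the gap open. We may thus assume that
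\[
F_p=\sum_{i=1}^L\lambda_i(p)F_i,
\]
where the $F_i$ are elementary, and the functions $\lambda_i\ge0$ are continuous and vanish on $\partial\DD$.

Let $q_p$ be the form of $K_p$ on $\cH^1$, and let $\Pi_p=\Pi(K_p)$. The operator $K_p-H_0$ now maps $\cH^j$ boundedly into $\cH^{j-1}$ for every $j\ge1$. The projection $\Pi_p$ is bounded from $L^2$ to $\cH^1$, and
\[
\Pi_p=(H_0+1)^{-1}\big[\Pi_p(K_p+1)\Pi_p-(K_p-H_0)\Pi_p\big].
\]
By induction, $\|\Pi_pu\|_k\le C\|u\|$ uniformly in $p$. The gap is uniform as well, and $q_p(u)\ge\frac12\|u\|_1^2-C\|u\|^2$. Hence there is $\kappa>0$ such that
\begin{equation}\label{signs}
q_p(u)\le-\kappa\|u\|_k^2\quad\text{on }\Ran\Pi_p,\qquad
q_p(u)\ge\kappa\|u\|_1^2\quad\text{on }\cH^1\cap\ker\Pi_p .
\end{equation}

\subsubsection{Step 3: removing the nonlocal term}
Apply Theorem \ref{local} with a small $\delta$, and define bounded Hermitian forms on $\cH^1$ by
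\[
q_{p,t}=q_p+t\sum_{i=1}^L\lambda_i(p)(g_i-F_i),\qquad 0\le t\le1 .
\]
Let $u_+\in\cH^1\cap\ker\Pi_p$ and $u_-\in\Ran\Pi_p$. From \eqref{low}--\eqref{close} and \eqref{signs} we obtain
\[
q_{p,t}(u_+)\ge(\kappa-C\delta)\|u_+\|_1^2,\qquad q_{p,t}(Ju_-)\le-(\kappa-C\delta)\|u_-\|_k^2 .
\]
The constant $C$ involves only the $\lambda_i$ and the norms of $q_p$ and $F_i$ on $\cH^1$, so it does not depend on $\delta$. Choose $\delta$ so small that $C\delta\le\kappa/2$, and that $(J-1)\Pi_p$ has norm at most $1/2$ on $\cH^1$.

Then $1+(J-1)\Pi_p$ is invertible on $\cH^1$. Every $v\in\cH^1$ can therefore be written as $v=u_++Ju_-$ with $u_\pm$ as above. Setting $v'=u_+-Ju_-$, we find
\[
\operatorname{Re}q_{p,t}(v',v)=q_{p,t}(u_+)-q_{p,t}(Ju_-)\ge\frac\kappa2\big(\|u_+\|_1^2+\|u_-\|_k^2\big).
\]
Both $\|v\|_1^2$ and $\|v'\|_1^2$ are bounded by a constant times the right-hand side. Thus the operator from $\cH^1$ to its dual defined by $q_{p,t}$ is bounded below in norm. Being Hermitian, it is invertible.

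\subsubsection{Step 4: back to Schr\"odinger operators}
The form of $H(a,V)$ is the local form with $\sigma=1$, $\alpha=-a$ and $U=V+|a|^2$. Consequently
\[
q_{p,t}(u)=\int_X\big(w|\nabla_Au|^2+2\alpha\cdot\mathbf j(u)+U|u|^2\big)+(1-t)\langle u,F_pu\rangle,
\]
where $w\ge1$, and the coefficients are continuous functions of $(p,t)$ with values in $\cE$. Multiplication by $w^{-1/2}$ is an automorphism of $\cH^1$. An integration by parts shows that $\psi\mapsto q_{p,t}(w^{-1/2}\psi)$ is the form of
\[
K_{p,t}=H\Big(-\frac\alpha w,\ \frac Uw-\frac{|\alpha|^2}{w^2}+\frac{\Delta\sqrt w}{\sqrt w}\Big)+(1-t)\,w^{-1/2}F_p\,w^{-1/2}.
\]
This is a continuous family of generalized Hamiltonians. Note that $\alpha=0$ in case (c), so no vector potential is created there. The family is gapped by Step 3. It equals $K_p$ if $t=0$ or $p\in\partial\DD$, and its nonlocal term vanishes at $t=1$. Hence $p\mapsto K_{p,1}$ is the required extension. \qed

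\subsection{Proof in case (b)}
It suffices to show that the inclusion of class (b) in class (a) is a weak equivalence on gapped potentials. Let $(a_p,V_p)$, $p\in\DD$, be a gapped family such that $V_p$ is a constant function for $p\in\partial\DD$. After a reparametrization, this holds for all $p$ in an open neighbourhood $\mathcal N$ of $\partial\DD$.

Choose a continuous $\chi:\DD\to[0,1]$, equal to $0$ on $\partial\DD$ and to $1$ outside $\mathcal N$. Choose $M>2\sup_p\|V_p\|_\infty$, and set
\[
m_p=\chi(p)\sqrt{2\big(V_p-V_p(0)+M\big)} .
\]
Then $V_p-m_p^2/2$ is a constant function for every $p$. For $1/\eps\in2\pi\N$, let $\theta_p=\eps m_p\sin(x_1/\eps)$ and $a'_p=\nabla^\perp\theta_p$, where $\nabla^\perp=(-\partial_2,\partial_1)$. The path
\[
\big(a_p+ta_p',\ V_p-t^2m_p^2/2\big),\qquad 0\le t\le1,
\]
is stationary on $\partial\DD$ and ends in class (b). Along it, the quadratic form changes by
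\[
-2t\int\nabla^\perp\theta_p\cdot\mathbf j(u)+\int\big(2t\,a_p\cdot a_p'+t^2|a_p'|^2-t^2m_p^2/2\big)|u|^2 .
\]
The first integral is $O(\eps)\|u\|_1^2$ by identity \eqref{dbar} below. Up to $O(\eps)$, the coefficient in the second one is a combination of $\cos(x_1/\eps)$ and $\cos(2x_1/\eps)$, with amplitudes bounded in $C^1$. An integration by parts shows that it also contributes $O(\eps)\|u\|_1^2$. For small $\eps$ the path is therefore gapped. \qed

\subsection{Proof of Corollary \ref{labels}}
Part (i) follows from Theorem \ref{main} and Lemma \ref{tori}.

For (ii), recall that gaps are stable under small changes of $B$ \cite{N86}, and that the density and the Chern markers depend continuously on $B$. The latter follows from the kernel estimates of magnetic perturbation theory \cite{N02}, as in \cite[Section 2]{CMM}. Small changes of $(a,V)$ are small form perturbations, locally uniformly in $B$. The integer label is thus locally constant, and the set $\mathcal U$ of gapped triples with a given label is open.

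The path components of $\mathcal U$ are open, and so are their images under the projection to $B$. Let $O$ be the set of fields with $c_0+c_1\cdot\varphi>0$, or the set of all fields if the label is zero. On $\R^3$ we remove $B=0$ from $O$. In all cases $O$ is connected, and it is nonempty exactly when $c_1\ne0$ or $c_0\ge0$. By (i), the images of the components cover $O$ and are pairwise disjoint in $O$. Each of them meets $O$, because an open set cannot consist of $B=0$ alone. Hence there is exactly one component if $O$ is nonempty, and none otherwise. \qed

\section{Proof of Theorem \ref{local}}\label{s3}

Write $F_i(u)=\pm\sum_\gamma\omega_i(\gamma)|\langle f_i,\tau_\gamma^*u\rangle|^2$. We work in a single cell and then sum over magnetic translates. Throughout, $\eta>0$ is a small parameter, and the constants $C$ are independent of $\eta$ and of the parameters chosen after it.

\subsection{The plane}
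Let $z=x_1+\iu x_2$ and
\[
D=\nabla_{A,1}+\iu\nabla_{A,2}=2e^{-b|z|^2/4}\,\bar\partial\,e^{b|z|^2/4}.
\]
We have $DD^*=H_0+b$, and $|Du|^2=|\nabla_Au|^2-\operatorname{curl}\mathbf j(u)-b|u|^2$ for smooth $u$. Hence, for $\theta\in\cE$ and $u\in\cH^1$,
\begin{equation}\label{dbar}
\int\theta|Du|^2=\int\big(\theta|\nabla_Au|^2+\nabla^\perp\theta\cdot\mathbf j(u)-b\theta|u|^2\big).
\end{equation}
For $\theta\ge0$ this is a local form. It penalizes the failure of $Du=0$. The next lemma shows that on solutions of $Du=0$, a potential can imitate a nonlocal form.

\begin{lemma}\label{runge}
Let $O\subset\R^2$ be bounded, open and connected, let $f\in L^2(O)$, and let $\eta>0$. There exist a real $W\in C_c^\infty(O)$ and $\Lambda>0$ such that, whenever $u,Du\in L^2(O)$,
\[
\Big||\langle f,u\rangle|^2-\int W|u|^2\Big|\le\eta\|u\|^2_{L^2(O)}+\Lambda\|Du\|^2_{L^2(O)} .
\]
\end{lemma}

\begin{proof}
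All norms are taken in $L^2(O)$. Let $\mathcal B$ be the closed subspace of those $\psi$ for which $D\psi=0$, that is, for which $\hat\psi=e^{b|z|^2/4}\psi$ is holomorphic. Fix $z_0\in O$. The functionals $\psi\mapsto\hat\psi^{(j)}(z_0)$ are bounded on $\mathcal B$. Their common kernel is trivial, since $O$ is connected, so they span a dense subspace of the dual. Thus $\langle f,\cdot\rangle$ is approximated in norm on $\mathcal B$ by a finite sum $\sum_js_j\hat\psi^{(j)}(z_0)$. By holomorphy,
\[
\Big|\sum_js_j\hat\psi^{(j)}\Big|^2=S|\hat\psi|^2,\qquad S=\sum_{j,l}s_j\bar s_l\,\partial^j\bar\partial^{\,l},
\]
and $S$ is a real differential operator. By the Cauchy estimates, $S|\hat\psi|^2$ is Lipschitz near $z_0$, with constant bounded by a multiple of $\|\psi\|^2$. We may therefore replace its value at $z_0$ by its average against a sufficiently concentrated smooth probability density $\rho$. Set $W=e^{b|z|^2/2}S^t\rho$, where $S^t$ is the transpose. If both approximations are good enough, the form $E(u)=|\langle f,u\rangle|^2-\int W|u|^2$ satisfies
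\[
|E(\psi)|\le\tfrac\eta4\|\psi\|^2,\qquad\psi\in\mathcal B .
\]

For a general $u$, the Cauchy transform on the bounded set $O$ gives a solution of $Dv=Du$ with $\|v\|\le C_O\|Du\|$. Then $\psi=u-v\in\mathcal B$. Since $E$ is bounded on $L^2(O)$, we get $|E(u)|\le\frac\eta2\|\psi\|^2+\Lambda_0\|v\|^2$ for some $\Lambda_0$. The lemma follows from $\|\psi\|^2\le2\|u\|^2+2\|v\|^2$.
\end{proof}

We apply the lemma on a grid. The grid has small area, so that the constraint $Du=0$ costs little. It also has a fine mesh, so that the values of $u$ on it nearly determine $\langle f_i,u\rangle$. For $1/\eps\in\N$ let
\[
\Gamma=\{x:\ \dist(x_1,\eps\Z)<\eta\eps\ \text{ or }\ \dist(x_2,\eps\Z)<\eta\eps\},
\]
and define $\Gamma'$ in the same way with $2\eta$ in place of $\eta$.

\subsubsection{Step 1: the map $J$}
Let $\chi$ be the indicator function of $\Gamma'$. In each unit cell $\Gamma'$ has area at most $8\eta$. The H\"older, Sobolev and diamagnetic inequalities on each cell give
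\[
\|\chi u\|\le C\eta^{1/4}\|u\|_1,
\]
uniformly in $\eps$. The operator $G=(DD^*+1)^{-1}$ is bounded from $L^2$ to $\cH^2$, so $\|\chi G\chi\|\le1/2$ for small $\eta$. Put
\[
v=(1-\chi G\chi)^{-1}\chi Du,\qquad Ju=u-D^*Gv .
\]
Then $v=\chi v$, and $\chi DJu=\chi Du-\chi(1-G)v=0$. Moreover $\|v\|\le2\|\chi Du\|\le C\eta^{1/4}\|u\|_2$. Therefore
\begin{equation}\label{Jplane}
DJu=0\ \text{ on }\Gamma',\qquad\|Ju-u\|_1\le C\eta^{1/4}\|u\|_2 .
\end{equation}

\subsubsection{Step 2: the forms $g_i$}
Let $Q$ be an open square with vertices in $\Z^2$ and sides parallel to the axes, containing the supports of all the $f_i$. The set $O=Q\cap\Gamma$ is connected. As $\eps\to0$ at fixed $\eta$, the functions $f_i^\eps=|\Gamma\cap\Omega|^{-1}\mathbf 1_\Gamma f_i$ converge weakly to $f_i$ in $L^2(Q)$. By Rellich's theorem we can fix $\eps$ such that
\[
|\langle f_i-f_i^\eps,u\rangle|\le\eta\|u\|_{1,Q}\qquad\text{for all $u$ and $i$.}
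\]
Let $W_i$ be the potential given by Lemma \ref{runge} for $f_i^\eps$, and set $U_i=\pm\sum_\gamma\omega_i(\gamma)W_i(\cdot-\gamma)\in\cE$. Apply the last estimate and the lemma to $\tau_\gamma^*u$, and sum over $\gamma$. The sets $Q+\gamma$ have bounded overlap, so for some $\Lambda'>0$
\begin{equation}\label{sum}
\Big|F_i(u)-\int U_i|u|^2\Big|\le C\eta\|u\|_1^2+\Lambda'\int_\Gamma|Du|^2,\qquad u\in\cH^1 .
\end{equation}

Choose a smooth periodic $\theta\ge0$, equal to $1$ on $\Gamma$ and supported in $\Gamma'$, and define
\[
g_i(u)=\int U_i|u|^2+\Lambda'\int\theta|Du|^2 .
\]
This is a local form by \eqref{dbar}. Estimate \eqref{sum} gives $g_i(u)\ge F_i(u)-C\eta\|u\|_1^2$. On $Ju$ the terms containing $\Lambda'$ vanish by \eqref{Jplane}, so
\[
g_i(Ju)\le F_i(Ju)+C\eta\|Ju\|_1^2\le F_i(u)+C\eta^{1/4}\|u\|_2^2 .
\]
For small $\eta$ this proves \eqref{low}--\eqref{close}. \qed

\subsection{Three or more dimensions}
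Choose $\eps\le\eta^{1+n/2}$ with $1/\eps\in\N$, and put $R=\eta\eps$. Let $Y=\eps\Z^n$. In a film, let $Y$ be the image of $\eps(\Z^2\times h\Z)$. The small cells $y+\eps\Omega$, $y\in Y$, tile $X$, and we call their volume $\nu$. For small $\eta$, each contains the closed ball $\overline B(y,2R)$ in its interior. Let $Q$ be a bounded open set, independent of $\eps$, containing every small cell that meets the support of some $f_i$.

The balls $B(y,R)$ will serve as contacts. We join them by wires of radius $r<R/2$, where $r$ is chosen last.

\subsubsection{Step 1: discretization}
Let $\mu$ be a probability measure with a smooth density of compact support in the open unit ball. Define
\[
u_y^s(z)=(\tau_y^*u)(sz)=e^{-\iu sA(y)\cdot z}u(y+sz),\qquad
\langle u\rangle_y=\int u_y^R\,d\mu,\qquad m_y(u)=\|u_y^R\|_\mu^2,
\]
where $\|\cdot\|_\mu$ is the norm of $L^2(\mu)$. Let $u_y^\circ$ be the mean of $\tau_y^*u$ over $\eps\Omega$. The Poincar\'e inequality on $\eps\Omega$ gives
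\[
\nu\,\|u_y^R-u_y^\circ\|_\mu^2\le C\eta^{-n}\eps^2\|u\|_{1,y+\eps\Omega}^2\le C\eta^2\|u\|^2_{1,y+\eps\Omega} .
\]

Fix one of the functions $f=f_i$. Sums over $y$ will run over the points of $Y$ where $f(y)\ne0$. There are at most $C/\nu$ of these. On each small cell meeting the support of $f$ we have $\tau_y^*f=f(y)+O(\eps)$. Hence
\begin{equation}\label{disc}
\begin{gathered}
\sum_y\nu\,m_y(u)\le C\|u\|_{1,Q}^2,\qquad
0\le\sum_y\nu\big(m_y(u)-|\langle u\rangle_y|^2\big)\le C\eta^2\|u\|_{1,Q}^2,\\
\Big|\langle f,u\rangle-\sum_y\nu\overline{f(y)}\langle u\rangle_y\Big|\le C\eta\|u\|_{1,Q}.
\end{gathered}
\end{equation}

Put $t_{yy'}=\pm\nu^2f(y)\overline{f(y')}$. For each pair $e=(y,y')$ of distinct points, taken in one order only, let $\kappa_e=|t_{yy'}|$ and $\zeta_e=-t_{yy'}/\kappa_e$. With $d_y=t_{yy}-\sum_{e\ni y}\kappa_e$, we have for all complex numbers $\xi_y$
\begin{equation}\label{net}
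\pm\Big|\sum_y\nu\overline{f(y)}\xi_y\Big|^2=\sum_e\kappa_e|\xi_y-\zeta_e\xi_{y'}|^2+\sum_yd_y|\xi_y|^2,
\qquad |d_y|+\sum_{e\ni y}\kappa_e\le C\nu .
\end{equation}

\subsubsection{Step 2: the wires}
For every $i$ and every pair $e=(y,y')$ we choose a smooth regular arc $\ell_e:[0,1]\to X$ from $y$ to $y'$, with the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item On $[0,\eta]$ and $[1-\eta,1]$ the arc runs at constant speed along radii of $B(y,2R)$ and $B(y',2R)$. In between, it avoids all the balls $\overline B(y'',2R)$, $y''\in Y$.
\item With their endpoints removed, all the arcs and all their $\Z^d$-translates are embedded and pairwise disjoint.
\item $\big|\exp(-\iu\int_{\ell_e}A)-\zeta_e\big|<\eta$.
\end{enumerate}
Such arcs exist. The complement of the balls is connected, which gives (W1), and we use radii that are distinct modulo $\Z^d$. Since $B\ne0$, this complement contains small circles enclosing an arbitrarily small nonzero flux. Going around one of them a suitable number of times gives (W3). Finally, we have finitely many immersed arcs in the torus $X/\Z^d$, whose dimension is at least three. A generic $C^1$-small perturbation of their middle parts gives (W2) and preserves the other two properties.

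From now on $\zeta_e$ denotes $\exp(-\iu\int_{\ell_e}A)$. The identity in \eqref{net} then holds up to an error of at most $C\eta\sum_y\nu|\xi_y|^2$.

\subsubsection{Step 3: the forms $g_i$ and the lower bound}
Define
\[
E_e(u)=\int_0^1|\ell_e'(t)|^2\int|\nabla_Au(\ell_e(t)+rz)|^2d\mu(z)\,dt,\qquad
\Phi_y(u)=R\int_r^R\!\!\int|\nabla_Au(y+sz)|^2d\mu(z)\,ds .
\]
Both have the form $\int\sigma|\nabla_Au|^2$ with $0\le\sigma\in C_c^\infty(X)$, while $m_y(u)$ has the form $\int U|u|^2$ with $U\in C_c^\infty(X)$. Set
\[
g^0=\sum_e\kappa_e\big(E_e+3\eta^{-1}(\Phi_y+\Phi_{y'})\big)+\sum_yd_y\,m_y,\qquad
g_i(u)=\sum_\gamma\omega_i(\gamma)\,g^0(\tau_\gamma^*u).
\]
Then $g_i$ is a local form with $\alpha=0$.

By density we may take $u$ smooth. Since $z\cdot A(z)=0$, we have $|\partial_su_y^s(z)|\le|\nabla_Au(y+sz)|$ for $|z|\le1$. The Cauchy--Schwarz inequality gives
\[
\|u_y^R-u_y^r\|_\mu^2\le\Phi_y(u).
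\]
Next, integrate the covariant derivative along the translated arc $\ell_e+rz$. Using $\int_{\ell_e+rz}A=\int_{\ell_e}A+rA(z)\cdot(y'-y)$, we obtain
\[
\|u_y^r-\zeta_ee^{\iu\beta}u_{y'}^r\|_\mu^2\le E_e(u),\qquad\beta(z)=2rA(y'-y)\cdot z=O(r).
\]
Write $T=|\langle u\rangle_y-\zeta_e\langle u\rangle_{y'}|$. These two estimates and the triangle inequality yield
\[
T\le\|u_y^R-\zeta_eu_{y'}^R\|_\mu\le E_e^{1/2}+T',\qquad T'=\Phi_y^{1/2}+\Phi_{y'}^{1/2}+Cr\,m_{y'}^{1/2} .
\]
It follows that $E_e\ge T^2-2TT'\ge T^2-\eta T^2-\eta^{-1}T'^2$. Since $T^2\le2(m_y+m_{y'})$ and $r\le\eta$,
\[
E_e+3\eta^{-1}(\Phi_y+\Phi_{y'})\ge|\langle u\rangle_y-\zeta_e\langle u\rangle_{y'}|^2-C\eta(m_y+m_{y'}).
\]
Together with \eqref{disc} and \eqref{net}, this gives
\[
g^0(u)\ge\pm|\langle f,u\rangle|^2-C\eta\|u\|_{1,Q}^2 .
\]
Summing over magnetic translates proves \eqref{low} for small $\eta$.

\subsubsection{Step 4: the map $J$}
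For a bounded set $S$ let $[u]_S=\sup_S(|u|+|\nabla_Au|)$. The Sobolev embedding, applied to each $\tau_\gamma^*u$, gives
\begin{equation}\label{sob}
\sum_\gamma[u]_{S+\gamma}^2\le C_S\|u\|_k^2 .
\end{equation}

We first modify $u$ at the contacts. Let $\chi\in C_c^\infty(B(0,2))$ equal $1$ on the closed unit ball, and put
\[
J_1u(x)=u(x)+\sum_{y\in Y}\chi\Big(\frac{x-y}R\Big)\big(u(y)e^{\iu A(y)\cdot x}-u(x)\big).
\]
On $S=B(y,2R)$ the last factor is at most $2R[u]_S$ in modulus, and its covariant gradient is at most $C[u]_S$. These balls fill a fraction $O(\eta^n)$ of each unit cell. By \eqref{sob},
\begin{equation}\label{J1}
\|J_1u-u\|_1\le C\eta^{n/2}\|u\|_k .
\end{equation}
The map $J_1$ commutes with every $\tau_\gamma$.

Next we interpolate along a wire $\ell=\ell_e$. In a tubular neighbourhood of $\ell$, consider the phase whose value at $\ell(t)+v$, for $v\perp\ell'(t)$, is
\[
\int_{\ell|_{[0,t]}}A+A(\ell(t))\cdot v .
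\]
Its gradient equals $A$ on $\ell$. On the two radial pieces of $\ell$ it agrees with $A(y)\cdot x$ and with $\int_\ell A+A(y')\cdot x$, respectively. Using cutoffs supported in the balls of radius $2R$, we replace it by these two functions in $B(y,3R/2)$ and $B(y',3R/2)$. The resulting phase $\vartheta$ satisfies $\nabla\vartheta=A$ on the middle piece of $\ell$, and $|\nabla\vartheta-A|\le CR$ on the radial pieces.

Let $\lambda(t)$ be smooth, equal to $0$ for $t\le\eta$ and to $1$ for $t\ge1-\eta$, with $\int\lambda'^2\le1+C\eta$. Extend it to be constant on the normal discs, and set
\[
\psi_e[u]=e^{\iu\vartheta}\big((1-\lambda)u(y)+\lambda\zeta_eu(y')\big).
\]
This function does not depend on $r$, and it agrees with $J_1u$ in $B(y,R)$ and $B(y',R)$. The radial pieces are traversed with speed $2R/\eta$, so
\begin{equation}\label{wire}
\int_0^1|\ell'|^2\,|\nabla_A\psi_e[u](\ell(t))|^2dt\le(1+C\eta)|u(y)-\zeta_eu(y')|^2+\frac{CR^4}\eta\big(|u(y)|^2+|u(y')|^2\big).
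\end{equation}

Let $\Sigma_e$ be the part of $\ell_e$ outside $B(y,R/2)\cup B(y',R/2)$. By (W2), these compact arcs and their translates are pairwise disjoint. An arc has zero capacity in dimension $n\ge3$. Hence there are smooth cutoffs $\chi_e^r$, equal to $1$ within distance $r$ of $\Sigma_e$, whose supports shrink to $\Sigma_e$ and whose $H^1$ norms tend to zero as $r\to0$. For instance, smooth the function of $\dist(x,\Sigma_e)$ which interpolates logarithmically between the distances $2r$ and $\sqrt r$. For small $r$, all these cutoffs and their translates have disjoint supports. Define
\[
Ju=J_1u+\sum_{\gamma\in\Z^d}\sum_{i,e}\tau_\gamma\Big(\chi_e^r\big(\psi_e[\tau_\gamma^*u]-J_1\tau_\gamma^*u\big)\Big).
\]
Near $\Sigma_e$, the $C^1$ norm of $\psi_e[u]-J_1u$ is bounded by a multiple of $[u]_S$, with a constant and a bounded set $S$ that do not depend on $r$. By \eqref{sob}, the norm of $J-J_1:\cH^k\to\cH^1$ tends to zero as $r\to0$. Together with \eqref{J1}, this proves \eqref{close} when first $\eta$ and then $r$ are small.

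\subsubsection{Step 5: the upper bound}
On every contact $B(y,R)$ we have $Ju=u(y)e^{\iu A(y)\cdot x}$. Thus
\[
m_y(Ju)=|u(y)|^2,\qquad\Phi_y(Ju)\le CR^4|u(y)|^2 .
\]
Within distance $r$ of $\ell_e$ we have $Ju=\psi_e[u]$. As $r\to0$, the quantity $E_e(Ju)$ therefore converges to the left-hand side of \eqref{wire}, as a quadratic form in the two numbers $u(y)$ and $u(y')$. There are finitely many wires, and $R\le\eta$. For small $r$, \eqref{net} gives
\[
g^0(Ju)\le\pm\Big|\sum_y\nu\overline{f(y)}u(y)\Big|^2+C\eta\sum_y\nu|u(y)|^2\le\pm|\langle f,u\rangle|^2+C\eta[u]_Q^2 .
\]
In the last step we used that the Riemann sum differs from $\langle f,u\rangle$ by at most $C\eps[u]_Q$. The map $J$ commutes with every $\tau_\gamma$, and $Q$ does not depend on $\eta$. Summing over translates and using \eqref{sob} proves \eqref{up} for small $\eta$. \qed

\appendix

\section{The observable algebra}\label{appA}

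The following facts are standard, see \cite{Be}. We include the short proof for our definitions.

\begin{lemma}\label{algebra}
The space $\Alg$ is a $C^*$-algebra, isomorphic to $(\cC\rtimes_B\Z^d)\otimes\mathcal K$, where $\mathcal K$ denotes the compact operators. It is stable under multiplication by functions in $\cE$. If $F=F^*\in\Alg$ and $K=H(a,V)+F$ is gapped, then $\Pi(K)\in\Alg$, and $\Pi(K)$ is norm continuous in $(a,V,F)$.
\end{lemma}

\begin{proof}
Let $T$ be a compact operator with $T=\mathbf 1_ST\mathbf 1_S$ for a bounded set $S$. Put $[\omega,T]=\sum_\gamma\omega(\gamma)\tau_\gamma T\tau_\gamma^*$. Its norm is at most $C_S\|\omega\|_\infty\|T\|$, so finite rank approximation shows that $[\omega,T]\in\Alg$. The span of these operators is closed under adjoints. It is closed under products because
\[
[\omega,T]\,[\omega',T']=\sum_{\beta\in\Z^d}\big[\omega\,\omega'(\cdot+\beta),\ T\tau_\beta T'\tau_\beta^*\big],
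\]
and this sum is finite.

Identify $L^2(X)$ with $\ell^2(\Z^d)\otimes L^2(\Omega)$ through $u\mapsto(\mathbf 1_\Omega\tau_\gamma^*u)_\gamma$. Then $\Alg$ is the closed span of the operators $\omega S_\beta\otimes T$, where $S_\beta$ is a magnetic shift on $\ell^2(\Z^d)$ and $T$ is compact. This is the stated isomorphism.

If $V\in\cE$, then $V(x+\gamma)$ is approximated, uniformly in $x\in S$ and $\gamma$, by finite sums $\sum_jV(x_j+\gamma)\chi_j(x)$, where $(\chi_j)$ is a fine partition of unity. Hence $V[\omega,T]\in\Alg$.

Let $G=(H_0+M)^{-1}$. The operators $G$ and $\nabla_AG$ commute with the $\tau_\gamma$. Their blocks between $\Omega$ and $\Omega+\beta$ are compact, and decay exponentially in $\beta$ by the Combes--Thomas estimate. So they belong to $\Alg$. Since
\[
K-H_0=2\iu a\cdot\nabla_A+\iu\operatorname{div}a+|a|^2+V+F,
\]
the operator $(K-H_0)G$ belongs to $\Alg$ and is continuous in $(a,V,F)$. Its norm is less than one for large $M$. Thus $(K+M)^{-1}=G(1+(K-H_0)G)^{-1}$ belongs to $\Alg$ and is continuous as well. When $K$ is gapped, $\Pi(K)$ is obtained from this resolvent by applying a continuous function that vanishes at zero, and the same function works for nearby triples.
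\end{proof}

\section{Projections over noncommutative tori}\label{appB}

For $\cC=\C$ we have $\Alg\cong\mathcal A_\varphi\otimes\mathcal K$, where $\mathcal A_\varphi$ is the noncommutative $d$-torus with flux $\varphi$. Let $d\in\{2,3\}$. We use the following published results.
\begin{enumerate}[label=(B\arabic*)]
\item The label identifies $K_0(\mathcal A_\varphi)$ with $\Z\times\Z$ for $d=2$, and with $\Z\times\Z^3$ for $d=3$. The trace per unit cell of the class $(c_0,c_1)$ is $c_0+c_1\cdot\varphi$, and $c_1$ is its Chern marker \cite{PV,C,El,Be}.
\item If some component of $\varphi$ is irrational, then projections with the same $K_0$-class are Murray--von Neumann equivalent, and the classes of nonzero projections are exactly those of positive trace \cite{R83,R88}.
\item If $d=2$ and $\varphi$ is rational, then $\mathcal A_\varphi\otimes\mathcal K\cong C(\mathbb T^2)\otimes\mathcal K$ \cite{R83}.
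\end{enumerate}

\begin{lemma}\label{tori}
Two projections in $\Alg$ are homotopic if and only if they have the same label. A nonzero label belongs to a projection if and only if $c_0+c_1\cdot\varphi>0$.
\end{lemma}

\begin{proof}
In a stable $C^*$-algebra, Murray--von Neumann equivalent projections are homotopic. For irrational flux the lemma therefore follows from (B1) and (B2).

For rational flux we have $\Alg\cong C(\mathbb T^d)\otimes\mathcal K$. For $d=2$ this is (B3). For $d=3$, choose a basis of $\Z^3$ with one vector parallel to $B$. Then $\mathcal A_\varphi$ is the tensor product of $C(\mathbb T)$ with a rational noncommutative two-torus, and (B3) applies again. Homotopy classes of projections are now isomorphism classes of complex vector bundles on $\mathbb T^d$, and the trace is a positive multiple of the rank. Since $d\le3$, every bundle of positive rank is the sum of a line bundle and a trivial bundle. Such bundles are thus classified by the rank and the first Chern class, as are the elements of $K^0(\mathbb T^d)$, and every pair with positive rank occurs.
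\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} Y.~Aharonov and A.~Casher, Ground state of a spin-$1/2$ charged particle in a two-dimensional magnetic field, Phys. Rev. A 19 (1979), 2461--2462.

\bibitem{AGQ} H.~Ammari, Y.~Gao and J.~Qiu, The Maxwell Bethe--Sommerfeld problem I: Thin-layer induction and results for planar TE modes, arXiv:2611.20188.

\bibitem{ASS} J.~E.~Avron, R.~Seiler and B.~Simon, Homotopy and quantization in condensed matter physics, Phys. Rev. Lett. 51 (1983), 51--53.

\bibitem{BB} M.~Bellieud and G.~Bouchitt\'e, Homogenization of elliptic problems in a fiber reinforced structure. Non local effects, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 26 (1998), 407--436.

\bibitem{Be} J.~Bellissard, $K$-theory of $C^*$-algebras in solid state physics, Lecture Notes in Phys. 257, Springer, 1986, 99--156.

\bibitem{BC} C.~A.~Berger and L.~A.~Coburn, Heat flow and Berezin--Toeplitz estimates, Amer. J. Math. 116 (1994), 563--590.

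\bibitem{BCD} M.~Briane and J.~Casado-D\'iaz, Two-dimensional div-curl results: application to the lack of nonlocal effects in homogenization, Comm. Partial Differential Equations 32 (2007), 935--969.

\bibitem{CES} M.~Camar-Eddine and P.~Seppecher, Closure of the set of diffusion functionals with respect to the Mosco-convergence, Math. Models Methods Appl. Sci. 12 (2002), 1153--1176.

\bibitem{CS} J.-H.~Chung and J.~Shapiro, Topological classification of insulators: III. Non-interacting spectrally-gapped systems in all dimensions, arXiv:2602.12512.

\bibitem{C} A.~Connes, $C^*$-alg\`ebres et g\'eom\'etrie diff\'erentielle, C. R. Acad. Sci. Paris 290 (1980), 599--604.

\bibitem{CMM} H.~D.~Cornean, D.~Monaco and M.~Moscolari, Beyond Diophantine Wannier diagrams: Gap labelling for Bloch--Landau Hamiltonians, J. Eur. Math. Soc. 23 (2021), 3679--3705; arXiv:1810.05623.

\bibitem{El} G.~A.~Elliott, On the $K$-theory of the $C^*$-algebra generated by a projective representation of a torsion-free discrete abelian group, in Operator Algebras and Group Representations I, Pitman, 1984, 157--184.

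\bibitem{E} M.~Engli\v s, Density of algebras generated by Toeplitz operators on Bergman spaces, Ark. Mat. 30 (1992), 227--243.

\bibitem{G} M.~Gromov, Partial Differential Relations, Springer, 1986.

\bibitem{K} A.~Kitaev, Periodic table for topological insulators and superconductors, AIP Conf. Proc. 1134 (2009), 22--30.

\bibitem{L} A.~S.~Lyskova, Topological characteristics of the spectrum of the Schr\"odinger operator in a magnetic field and in a weak potential, Theoret. Math. Phys. 65 (1985), 1218--1225.

\bibitem{M} J.~P.~May, A Concise Course in Algebraic Topology, University of Chicago Press, 1999.

\bibitem{N86} G.~Nenciu, Stability of energy gaps under variations of the magnetic field, Lett. Math. Phys. 11 (1986), 127--132.

\bibitem{N02} G.~Nenciu, On asymptotic perturbation theory for quantum mechanics: almost invariant subspaces and gauge invariant magnetic perturbation theory, J. Math. Phys. 43 (2002), 1273--1298.

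\bibitem{PV} M.~Pimsner and D.~Voiculescu, Exact sequences for $K$-groups and Ext-groups of certain cross-product $C^*$-algebras, J. Operator Theory 4 (1980), 93--118.

\bibitem{R83} M.~A.~Rieffel, The cancellation theorem for projective modules over irrational rotation $C^*$-algebras, Proc. London Math. Soc. 47 (1983), 285--302.

\bibitem{R88} M.~A.~Rieffel, Projective modules over higher-dimensional non-commutative tori, Canad. J. Math. 40 (1988), 257--338.

\bibitem{SW1} J.~Shapiro and M.~I.~Weinstein, Tight-binding reduction and topological equivalence in strong magnetic fields, arXiv:2010.12097.

\bibitem{SW2} J.~Shapiro and M.~I.~Weinstein, Is the continuum SSH model topological?, arXiv:2107.09146.

\bibitem{St} P.~St\v reda, Quantised Hall effect in a two-dimensional periodic potential, J. Phys. C 15 (1982), L1299--L1303.

\bibitem{TKNN} D.~J.~Thouless, M.~Kohmoto, M.~P.~Nightingale and M.~den Nijs, Quantized Hall conductance in a two-dimensional periodic potential, Phys. Rev. Lett. 49 (1982), 405--408.

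\bibitem{W} G.~H.~Wannier, A result not dependent on rationality for Bloch electrons in a magnetic field, Phys. Status Solidi B 88 (1978), 757--765.

\end{thebibliography}

\end{document}
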